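\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{cor}[lem]{Corollary}
\newtheorem{deff}[lem]{Definition}
\newtheorem{remark}[lem]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\GL}{{\rm GL}}
\newcommand{\bG}{\overline{G}}
\newcommand{\ZS}{\mathcal Z_S}
\newcommand{\Wh}{\operatorname{Wh}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\vol}{\operatorname{vol}}

\title{On Jacquet's local converse problem for covering groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\bG$ be an $n$-fold central cover of $\GL_r(D)$, where $D$ is a $p$-adic field or a central division algebra over one. Whittaker models for $\bG$ are in general not unique, and the Rankin--Selberg integrals satisfy a functional equation in which the $\gamma$-factor is replaced by a matrix. We prove that the $\gamma$-matrices of the twists of rank $\lfloor r/2\rfloor$ determine every generic irreducible genuine representation of $\bG$. For the linear group $\GL_r$ over a field this is Jacquet's conjecture, proven by Chai and by Jacquet and Liu. More generally, we show that a subspace of the Whittaker space of a representation of finite length is preserved by these matrices exactly when it comes from a subrepresentation. There is no restriction on the cover or on the residual characteristic.
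\end{abstract}

\section{Introduction}
Let $F$ be a finite extension of $\Q_p$, let $D$ be a central division algebra over $F$ and let $\bG$ be a topological central extension of $G=\GL_r(D)$, $r\geq 2$, by a cyclic group of order $n$. The main examples are the covers of $\GL_r(F)$ studied by Kazhdan and Patterson in \cite{KP}, but any cover is allowed, and $p$ may divide $n$. The local converse problem asks which twisted functional equations are needed to determine a generic irreducible representation. We show that for $\bG$ the twists of rank $\lfloor r/2\rfloor$ suffice.

For the linear group $\GL_r(F)$, Henniart proved in \cite{Hen} that twists of rank at most $r-1$ suffice. The bound was lowered to $r-2$, for $r\geq3$, by Chen, \cite{Chen}, and by Cogdell and Piatetski-Shapiro, \cite{CPS}. Jacquet conjectured the bound $\lfloor r/2\rfloor$. His conjecture was proven by Chai, \cite{Chai}, and by Jacquet and Liu, \cite{JL}, and another proof was given by Yan and Zhang, \cite{YZ}. All these works rest on the uniqueness of Whittaker models. The only local converse theorems for non-linear covers of higher rank that we know of concern the double cover of the symplectic group, where uniqueness persists, see \cite{Haan}.

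For $\bG$ uniqueness usually fails, and this has two effects. First, the Rankin--Selberg integrals no longer define a scalar $\gamma$-factor. Second, a generic representation is no longer determined by its cuspidal support: already for covers of $\GL_2(F)$, both constituents of a reducible principal series may be generic, see Section I.3 of \cite{KP}. Thus, the usual reduction of the problem to supercuspidal representations, \cite{JNS}, is not available.

We now describe our results. For $1\leq t\leq r-1$ let $\bG_t$ be the inverse image of the upper left block $\GL_t(D)$. Let $\pi$ be a genuine representation of $\bG$ of finite length and let $\tau$ be an irreducible anti-genuine representation of $\bG_t$. Their twisted Jacquet modules $\Wh(\pi)$ and $\Wh(\tau)$ are finite dimensional. The two families of zeta integrals of \cite{JPSS} take values in $\Wh(\pi)\otimes\Wh(\tau)$, and in Theorem \ref{FE} we show that they are related by
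$$\Psi^*(s,v,v')=\Gamma(s,\pi\times\tau)\,\Psi(s,v,v').$$
We call $\Gamma(s,\pi\times\tau)$ the $\gamma$-matrix. Like the local coefficients matrices of \cite{Sz} and \cite{GSS}, it is an endomorphism of a single space, so its conjugacy class is an invariant. For $\GL_r(F)$ it is the usual $\gamma$-factor, up to a sign independent of $\pi$.

Fix one integer $m$ with $\lfloor r/2\rfloor\leq m\leq r-1$, and let $\pi_1$ and $\pi_2$ be irreducible genuine representations of $\bG$. In Theorem \ref{converse} we prove that if a non-zero linear map $A:\Wh(\pi_1)\to\Wh(\pi_2)$ satisfies
\begin{equation}\label{intertwine}
(A\otimes 1)\,\Gamma(s,\pi_1\times\tau)=\Gamma(s,\pi_2\times\tau)\,(A\otimes 1)
\end{equation}
for all irreducible anti-genuine representations $\tau$ of $\bG_m$, then $\pi_1\cong\pi_2$. When the Whittaker spaces are one dimensional, \eqref{intertwine} is the equality of $\gamma$-factors, and we recover Jacquet's conjecture. The bound on $m$ cannot be lowered in this generality, since it is sharp for $\GL_r(F)$ when $r$ is prime and $p$ is large, \cite{ALST}. We do not know whether it is sharp for each individual cover.

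The converse theorem is deduced from Theorem \ref{main}, which says that a subspace of $\Wh(\pi)$ is preserved by the $\gamma$-matrices of rank $m$ if and only if it is the Whittaker space of a subrepresentation. It follows that, for irreducible $\pi$, the block entries of these matrices generate $\End\bigl(\Wh(\pi)\bigr)$, and that the traces of their products form a complete set of numerical invariants, see Corollary \ref{traces}. In contrast, the conjugacy classes of the individual $\gamma$-matrices do not always determine $\pi$, even when all the ranks up to $r-1$ are used, see Proposition \ref{example}.

The proof of Theorem \ref{main} follows the zero set of a Whittaker function with values in a quotient of $\Wh(\pi)$. The functional equation gives two rules for enlarging this set, one for each of the two standard mirabolic subgroups. For $\GL_r(F)$ the first rule goes back to \cite{Chen}. We apply the rules alternately, together with an averaging over the unipotent group and a passage to the closure, until the zero set contains the open Bruhat cell. The use of two twists whose ranks add up to $r-1$, one on each side, appears in a different form in \cite{YZ}. Our argument does not require the representation to be supercuspidal, unitary or irreducible.

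Section \ref{notation} fixes the notation and lists the facts we quote. Section \ref{whittaker} contains four lemmas on Whittaker functions. The $\gamma$-matrices are constructed in Section \ref{functional}. The converse theorem and its consequences occupy Section \ref{conv}, which ends with the example concerning conjugacy classes.

\section{General notation}\label{notation}
Let $q$ be the cardinality of the residue field of $F$. Let $B\subset G$ be the group of upper triangular matrices, let $U$ be its unipotent radical and let $Z\cong D^*$ be the group of scalar matrices. We write $e_1,\dots,e_r$ for the standard column vectors, and we identify a permutation $w$ with the matrix given by $we_j=e_{w(j)}$. Let $P$ be the subgroup of matrices whose last row is $(0,\dots,0,1)$, and let $P'$ be the subgroup of matrices whose first column is $e_1$.

For $0\leq k\leq r-1$ we denote by $G_k$ and $G'_k$ the copies of $\GL_k(D)$ in the upper left and lower right corners of $G$, and we put $U_k=U\cap G_k$. Let $C_k\cong D^k$ be the subgroup of $U$ whose non-zero off-diagonal entries lie in column $k+1$. For $a\in G_k$ let $\nu(a)\in q^{\Z}$ be the module of the automorphism $x\mapsto ax$ of $D^k$. For $0\leq t\leq r-1$ set
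$$w_t=\begin{pmatrix}0&I_{r-t}\\ I_t&0\end{pmatrix}.$$
Thus $w_0=I_r$, $w_te_{t+1}=e_1$, $w_te_r=e_{r-t}$ and $w_tG_tw_t^{-1}=G'_t$.

Fix a non-trivial character $\psi$ of $F$. We extend it to $D$ through the reduced trace, and to $U$ by $\psi(u)=\psi(u_{1,2}+\dots+u_{r-1,r})$. Vector spaces over $D$ carry the self dual measure.

Let $\mu_n\subset\C^*$ be the group of $n^{th}$ roots of unity and let
$$1\to\mu_n\to\bG\to G\to 1$$
be a topological central extension. The inverse image of $H\subset G$ is denoted by $\overline H$. We fix a lift of each $w_t$ and denote it by the same symbol. A representation or a function is genuine if $\zeta\in\mu_n$ acts on it by $\zeta$, and anti-genuine if $\zeta$ acts by $\zeta^{-1}$. Representations are smooth and complex unless they are called unitary.

We shall use the following two facts about $\bG$ and the groups $\bG_k$.
\begin{enumerate}
\item The cover splits uniquely over every algebraic unipotent subgroup, see Appendix I of \cite{MW}. By uniqueness, these splittings are compatible with inclusions and with conjugation. We use them to regard unipotent groups as subgroups of $\bG$.
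\item Irreducible representations are uniformly admissible, and Jacquet functors preserve finite length, see \cite{FP} and \cite{KS}. As in Section 4 of \cite{BZ}, uniform admissibility implies that the smooth vectors of an irreducible unitary representation form an irreducible representation.
\end{enumerate}

From now on $(\pi,V)$ is a genuine representation of $\bG$ of finite length. We set
$$\Wh(\pi)=V_{U,\psi}=V/\operatorname{span}\{\pi(u)v-\psi(u)v\mid u\in U,\ v\in V\},$$
and we call $\pi$ generic if $\Wh(\pi)\neq0$. The functor $\Wh$ is exact. By the theorem of M\oe glin and Waldspurger, proven for covering groups by Patel in \cite{Patel}, the degenerate Whittaker space of an irreducible representation is finite dimensional for every nilpotent orbit which is maximal among those having a non-zero such space. The orbit attached to $(U,\psi)$ has the largest dimension among the nilpotent orbits in $M_r(D)$. Hence
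$$\dim\Wh(\pi)<\infty.$$
For $v\in V$ and $g\in\bG$ let $W_v(g)$ be the image of $\pi(g)v$ in $\Wh(\pi)$. Then $W_v$ is genuine and $W_v(ug)=\psi(u)W_v(g)$ for $u\in U$. For an irreducible anti-genuine representation $(\tau,V')$ of $\bG_t$ we use the inverse character, that is, $\Wh(\tau)=V'_{U_t,\psi^{-1}}$. This space is finite dimensional as well, and $W_{v'}:\bG_t\to\Wh(\tau)$ is defined in the same way.

\section{Whittaker functions}\label{whittaker}
\subsection{Functions with small support}
\begin{lem}\label{small}
Let $H$ be $G_k$ or $G'_k$, where $0\leq k\leq r-1$. Let $K$ be a compact open subgroup of $\bG$ and let $e\in\Wh(\pi)$. There exists $v\in V$ with $W_v(1)=e$ and with the following property. If $g\in\overline H$ and $W_v(g)\neq0$, then
$$g=\zeta uh\quad\text{and}\quad W_v(g)=\zeta\psi(u)e$$
for some $\zeta\in\mu_n$, $u\in U\cap H$ and $h\in K\cap\overline H$.
\end{lem}
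\begin{proof}
We use induction on $k$. For $k=0$ any vector whose image is $e$ will do. Suppose that $v$ has the required property for $G_{k-1}$, and let $K_1\subset K$ be a compact open subgroup of $\bG_k$ which fixes $v$. For $g\in\bG_k$ let $\ell(g)$ be the last row of its image in $\GL_k(D)$. If $\phi\in C_c^\infty(C_k)$ and $v_1=\int_{C_k}\phi(c)\pi(c)v\,dc$, then
$$W_{v_1}(g)=W_v(g)\int_{D^k}\phi(c)\psi\bigl(\ell(g)c\bigr)\,dc,\qquad g\in\bG_k.$$
Choose $\phi$ so that its Fourier transform is the characteristic function of the compact open set $\ell(K_1)$. Then the restriction of $W_{v_1}$ to $\bG_k$ agrees with $W_v$ on $C_{k-1}\bG_{k-1}K_1$ and vanishes elsewhere. Hence $v_1$ has the required property for $G_k$.

For $G'_k$ the argument is the same. One replaces $C_k$ by the subgroup of $U$ whose off-diagonal entries lie in row $r-k$, and $\ell(g)$ by the first column of the image of $g^{-1}$ in $\GL_k(D)$.
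\end{proof}
Since $P'\subset UG'_{r-1}$, we obtain the following.
\begin{cor}\label{lift}
For every $e\in\Wh(\pi)$ there exists $v\in V$ such that $W_v(1)=e$ and $W_v(\overline{P'})\subset\C e$.
\end{cor}

\subsection{An exchange of roots}\label{roots}
Fix $1\leq t\leq r-1$. Let $Y$ be the abelian unipotent group whose off-diagonal entries lie in rows $1,\dots,t$ and columns $t+2,\dots,r$. Let $X$ be the abelian unipotent group whose off-diagonal entries lie in rows $t+1,\dots,r-1$ and columns $1,\dots,t$. Note that $X\subset P$. The next lemma adapts an argument from Section 2 of \cite{JPSS}.
\begin{lem}\label{exchange}
Let $v\in V$.
\begin{enumerate}
\item There is a compact subset of $Y$ which contains the support of $y\mapsto W_v(w_tay)$ for all $a\in\bG_t$.
\item There is a vector $v^\sharp$ in the span of $\pi(X)v$ such that for all $a\in\bG_t$
$$\int_YW_{v^\sharp}(w_tay)\,dy=W_v(w_ta).$$
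\end{enumerate}
\end{lem}
\begin{proof}
For $t+2\leq j\leq r$ let $Y_j\subset Y$ be the subgroup given by column $j$, and let $X_{j-1}\subset X$ be the subgroup given by row $j-1$. Put $Y_{\geq j}=Y_j\cdots Y_r$ and $Y_{\geq r+1}=1$. Let $y=1+\mathbf y\in Y_{\geq j}$ and $x=1+\mathbf x\in X_{j-1}$. Since $\mathbf{yx}=0$, we have $yxy^{-1}=1+\mathbf x-\mathbf{xy}$. The conjugate of this element by $w_ta$ lies in $U$, and its only superdiagonal entry which may be non-zero is $-(\mathbf{xy})_{j-1,j}$. Therefore, for every vector $v$,
\begin{equation}\label{fourier}
W_v(w_tayx)=\psi\bigl(-(\mathbf{xy})_{j-1,j}\bigr)W_v(w_tay).
\end{equation}
The first factor on the right depends only on $x$ and on the component $y_j\in Y_j$ of $y$. It puts $X_{j-1}$ and $Y_j$ in duality.

We prove both assertions with $Y_{\geq j}$ in place of $Y$, by descending induction on $j$. The case $j=r+1$ is trivial. Since $v$ is fixed by an open subgroup of $X_{j-1}$, \eqref{fourier} confines $y_j$ to a compact set independent of $a$. The vector $v$ has finitely many translates by this set. Applying the induction hypothesis to them gives the first assertion.

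Suppose that $v_{j+1}$ satisfies the second assertion for $Y_{\geq j+1}$. Let $\Omega$ be a compact open subgroup of $Y_j$ which fixes $v_{j+1}$. By \eqref{fourier} we may choose $\phi\in C_c^\infty(X_{j-1})$ so that $v_j=\int\phi(x)\pi(x)v_{j+1}\,dx$ satisfies
$$W_{v_j}(w_tay)=\vol(\Omega)^{-1}1_\Omega(y_j)\,W_{v_{j+1}}(w_tay),\qquad y\in Y_{\geq j}.$$
Integrating over $Y_{\geq j}$ shows that $v_j$ satisfies the second assertion for $Y_{\geq j}$.
\end{proof}
By the first assertion we may define
$$W_v^*(g)=\int_YW_v(w_tyg)\,dy,\qquad g\in\bG.$$
A change of variables gives
\begin{equation}\label{star}
W_v^*(a)=\nu(a)^{r-t-1}\int_YW_v(w_tay)\,dy,\qquad a\in\bG_t.
\end{equation}
For $0\leq k\leq r-1$ put $N_k=C_{k+1}\cdots C_{r-1}$. The group $G_kC_k$ normalizes $N_k$ and fixes the restriction of $\psi$ to it. We have $N_t=Y\cdot(U\cap G'_{r-t})$. Both $U_t$ and $U\cap G'_{r-t}$ normalize $Y$, and conjugation by $w_t$ takes them into $U$ without changing $\psi$. Hence
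\begin{equation}\label{equiv}
W^*_v(ug)=\psi(u)W^*_v(g),\qquad u\in U_tN_t.
\end{equation}

\subsection{Zero sets and Bruhat cells}
Given a subspace $S\subset\Wh(\pi)$ and $v\in V$, let $\ZS(v)\subset G$ be the set of elements whose lifts are mapped by $W_v$ into $S$. It is the zero set of $W_v$ modulo $S$. It is stable on the left under $U$. It is stable on the right under an open subgroup, and so it is closed. If $\bar g$ is a lift of $g\in G$, then
\begin{equation}\label{translate}
\ZS\bigl(\pi(\bar g)v\bigr)=\ZS(v)g^{-1}.
\end{equation}
We call a cell $BwB$ relevant if $w(j+1)\leq w(j)+1$ for all $j<r$. The following is a version of a familiar property of partial Bessel functions, compare \cite{CST}.
\begin{lem}\label{cells}
Let $\mathcal C\subset G$ be a closed union of Bruhat cells. Suppose that $\ZS(v)$ contains all the relevant cells in $\mathcal C$. Then there exists $v_0\in V$ such that $W_{v_0}(1)=W_v(1)$ and $\mathcal C\subset\ZS(v_0)$.
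\end{lem}
\begin{proof}
For a compact open subgroup $U^0\subset U$ put
$$v^0=\vol(U^0)^{-1}\int_{U^0}\psi(u)^{-1}\pi(u)v\,du.$$
Then $W_{v^0}(1)=W_v(1)$, and $\ZS(v^0)$ contains every right $U^0$-stable subset of $\ZS(v)$. In particular, no cell is lost when $v$ is replaced by $v^0$.

Order the cells in $\mathcal C$ by increasing length and let $\mathcal C_i$ be the union of the first $i$ of them. This set is closed. By induction, it is enough to show that if $\mathcal C_{i-1}\subset\ZS(v)$ and $\mathcal C_i\setminus\mathcal C_{i-1}=BwU$ is not relevant, then $BwU\subset\ZS(v^0)$ for a suitable $U^0$.

There is an open subgroup $K$ of $G$ such that $\mathcal C_{i-1}K\subset\ZS(v)$. The set $B\backslash(\mathcal C_i\setminus\mathcal C_{i-1}K)$ is compact and lies in $B\backslash BwU$. Hence $BwU\setminus BwU^0\subset\ZS(v)$ for all large $U^0$, and this set is then also contained in $\ZS(v^0)$.

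Choose $j$ with $w(j+1)\geq w(j)+2$. Enlarging $U^0$, we may assume that it contains an element $u$ of the root group at position $(j,j+1)$ with $\psi(u)\neq1$. If $g$ is a lift of an element of $Bw$, then $gug^{-1}$ is an element of $U$ with zero superdiagonal. Thus
$$W_{v^0}(g)=W_{v^0}(gu)=\psi(u)W_{v^0}(g).$$
It follows that $W_{v^0}$ vanishes over $Bw$, and therefore over $BwU^0$.
\end{proof}

\subsection{A completeness result}
For $\GL_t(F)$ the next lemma is due to Jacquet, Piatetski-Shapiro and Shalika, \cite{JPSS81}.
\begin{lem}\label{complete}
Let $\mathcal S$ be the space of smooth genuine functions $f:\bG_t\to\C$ which are compactly supported modulo $U_t$ and satisfy $f(ua)=\psi(u)f(a)$ for $u\in U_t$. If $f\in\mathcal S$ and
$$\int_{U_t\backslash G_t}f(a)W_{v'}(a)\,da=0$$
for every irreducible anti-genuine $(\tau,V')$ and every $v'\in V'$, then $f=0$.
\end{lem}
\begin{proof}
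Suppose that $f\neq0$. Write the $L^2$-completion of $\mathcal S$ as a direct integral of irreducible unitary representations $\sigma_x$. Choosing representatives for the elements of a basis of $\mathcal S$ gives linear maps $\Phi_x:\mathcal S\to\sigma_x$. Since $\mathcal S$ and the Hecke algebra of $\bG_t$ have countable dimension, almost all the $\Phi_x$ are equivariant. Also, $\Phi_x(f)\neq0$ on a set of positive measure. Passing to smooth vectors, we obtain an irreducible genuine representation $\sigma$ and an equivariant map $\Phi:\mathcal S\to\sigma$ with $\Phi(f)\neq0$.

Let $\tau$ be the contragredient of $\sigma$. Integration identifies the smooth dual of $\mathcal S$ with the space of smooth anti-genuine functions which transform on the left by $\psi^{-1}$. By Frobenius reciprocity, the transpose of $\Phi$ has the form $v'\mapsto\xi\circ W_{v'}$, where $\xi$ is a linear functional on $\Wh(\tau)$. Any $v'$ with $\langle\Phi(f),v'\rangle\neq0$ now contradicts the hypothesis.
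\end{proof}

\section{Functional equations}\label{functional}
In this section $1\leq t\leq r-1$ is fixed and $(\tau,V')$ is an irreducible anti-genuine representation of $\bG_t$. We follow the method of \cite{JPSS}, keeping track of the multiplicities.

\subsection{Zeta integrals}
For $v\in V$ and $v'\in V'$ define
\begin{align*}
\Psi(s,v,v')&=\int_{U_t\backslash G_t}W_v(a)\otimes W_{v'}(a)\,\nu(a)^{s-\frac{r-t}2}\,da,\\
\Psi^*(s,v,v')&=\int_{U_t\backslash G_t}W^*_v(a)\otimes W_{v'}(a)\,\nu(a)^{s-\frac{r-t}2}\,da.
\end{align*}
The integrands do not depend on the lift of $a$.
\begin{lem}\label{rational}
The integral $\Psi$ converges absolutely for $\operatorname{Re}(s)\gg0$ and $\Psi^*$ converges absolutely for $\operatorname{Re}(s)\ll0$. Both are rational functions of $q^{-s}$, and their poles in $\C^*$ lie in a finite set independent of $v$ and $v'$. On each fiber of $\nu$ in $\bG_t$, the functions $W_v$ and $W_v^*$ are compactly supported modulo $U_t$.
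\end{lem}
\begin{proof}
For $1\leq i\leq t$ let $z_i$ be the $n^{th}$ power of a lift of $\operatorname{diag}(\varpi I_i,I_{r-i})$, where $\varpi$ is a uniformizer of $F$. It is central in the inverse image of $G_i\times G'_{r-i}$. For $k\in\Z^t$ put $z^k=z_1^{k_1}\cdots z_t^{k_t}$. The images of these elements form a cocompact lattice in the diagonal subgroup of $G_t$. By the Iwasawa decomposition and smoothness, $\Psi$ is a finite sum of monomials in $q^{-s}$ multiplied by series of the form
\begin{equation}\label{series}
\sum_{k\in\Z^t}W_v(z^k)\otimes W_{v'}(z^k)\,T_1^{k_1}\cdots T_t^{k_t},\qquad T_i=c_i\,\nu(z_i)^s.
\end{equation}
Here the $c_i$ are fixed positive constants, $\nu(z_i)<1$, and $v,v'$ have been replaced by translates.

Since $v$ is fixed by an open subgroup of the root group at position $(i,i+1)$, we have $W_v(z^k)=0$ if some $k_i$ is sufficiently negative. This proves the assertion on the support of $W_v$.

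Let $R_i$ be the unipotent radical of the standard parabolic subgroup of type $(i,r-i)$. The Jacquet module $V_{R_i}$ has finite length, so it is annihilated by $Q_i(z_i)$ for some non-zero polynomial $Q_i$. Thus $Q_i\bigl(\pi(z_i)\bigr)v$ is a finite sum of vectors $\pi(u)v_1-v_1$ with $u\in R_i$. The Whittaker function of such a vector vanishes at $z^k$ once $k_i$ is large, whatever the other coordinates are. Hence, for large $k_i$, $W_v(z^k)$ satisfies in $k_i$ the linear recurrence given by $Q_i$. The same argument applies to $W_{v'}$ when $i<t$, while $z_t$ acts on $V'$ by a scalar.

It follows that for large $k_i$ the coefficients of \eqref{series} satisfy in $k_i$ a linear recurrence which depends only on $\pi$ and $\tau$. So there are polynomials $F_i$ with $F_i(0)=1$, depending only on $\pi$ and $\tau$, such that the product of \eqref{series} and $\prod_iF_i(T_i)$ is a Laurent polynomial. This proves the assertions on $\Psi$.

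By \eqref{star} and the first part of Lemma \ref{exchange}, there is $v_1\in V$ such that
$$W_v^*(a)=\nu(a)^{r-t-1}W_{v_1}(w_taw_t^{-1}),\qquad a\in\bG_t.$$
We repeat the argument with the elements $\operatorname{diag}(I_{t-i},\varpi^{-1}I_i)$ of $G_t$. Their conjugates by $w_t$ are $\operatorname{diag}(I_{r-i},\varpi^{-1}I_i)$, and $\nu>1$ on them. This gives the assertions on $W^*_v$ and $\Psi^*$.
\end{proof}

\begin{lem}\label{values}
Let $e\in\Wh(\pi)$ and $e'\in\Wh(\tau)$. There exist $v_1,v_2\in V$ and $v'\in V'$ such that for all $s$
$$\Psi(s,v_1,v')=\Psi^*(s,v_2,v')=e\otimes e'.$$
\end{lem}
\begin{proof}
Choose $v'$ with $W_{v'}(1)=e'$, and a compact open subgroup $K$ of $\bG$ such that $K\cap\bG_t$ fixes $v'$. Let $v_1$ be given by Lemma \ref{small} for $G_t$ and $K$. The integrand of $\Psi(s,v_1,v')$ equals $e\otimes e'$ on its support. Next, let $v_0$ be given by Lemma \ref{small} for $G'_t$ and $w_tKw_t^{-1}$, and put $v_2=\bigl(\pi(w_t)^{-1}v_0\bigr)^\sharp$. By Lemma \ref{exchange} and \eqref{star},
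$$W^*_{v_2}(a)=\nu(a)^{r-t-1}W_{v_0}(w_taw_t^{-1}).$$
So the integrand of $\Psi^*(s,v_2,v')$ also equals $e\otimes e'$ on its support. It remains to rescale $v_1$ and $v_2$.
\end{proof}

\subsection{The $\gamma$-matrix}
The group $\mu_n$ acts trivially on $V_{N_t,\psi}\otimes V'$, so this space is a representation of the linear group $G_t$.
\begin{lem}\label{dimension}
For all but finitely many values of $q^{-s}$,
$$\dim\Hom_{G_t}\bigl(V_{N_t,\psi}\otimes V',\nu^s\bigr)\leq\dim\Wh(\pi)\cdot\dim\Wh(\tau).$$
\end{lem}
\begin{proof}
For $0\leq k\leq t$ put $V_k=V_{N_k,\psi}$ and $V'_k=V'_{N_k\cap G_t,\psi^{-1}}$. Let $\mathcal V_t=V_t\otimes V'$. For $k<t$ let $\mathcal V_k$ be the space of coinvariants of $V_k\otimes V'_k$ under the diagonal action of $C_k$. In particular, $\mathcal V_0=\Wh(\pi)\otimes\Wh(\tau)$. We make $\mathcal V_k$ a representation of $G_k\ltimes C_k$ by letting $G_k$ act diagonally and $C_k$ act on the first factor.

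Let $1\leq k\leq t$. The group $G_k$ has two orbits on the characters of $C_k$, and the stabilizer of $\psi$ is $G_{k-1}C_{k-1}$. Also, $(\mathcal V_k)_{C_k,\psi}=V_{k-1}\otimes V'_{k-1}$. Viewing $\mathcal V_k$ as a sheaf on the dual of $C_k$, as in Section 5 of \cite{BZ}, we obtain an exact sequence of representations of $G_k$,
$$0\to\operatorname{ind}_{G_{k-1}C_{k-1}}^{G_k}\bigl(V_{k-1}\otimes V'_{k-1}\bigr)\to\mathcal V_k\to(\mathcal V_k)_{C_k}\to0,$$
where the induction is compact and unnormalized. The last term is a quotient of $V_{R_k}\otimes V'_{R_k\cap G_t}$, on which $z_k$ satisfies a non-zero polynomial. Since $\nu(z_k)\neq1$, this term has no non-zero map to $\nu^s$, except for finitely many values of $q^{-s}$. For the remaining values, Frobenius reciprocity gives an injection
$$\Hom_{G_k}(\mathcal V_k,\nu^s)\hookrightarrow\Hom_{G_{k-1}C_{k-1}}\bigl(V_{k-1}\otimes V'_{k-1},\nu^{s+1}\bigr)=\Hom_{G_{k-1}}(\mathcal V_{k-1},\nu^{s+1}).$$
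Composing these injections proves the lemma.
\end{proof}

\begin{thm}\label{FE}
There is a unique rational function $\Gamma(s,\pi\times\tau)$ of $q^{-s}$, with values in $\End\bigl(\Wh(\pi)\otimes\Wh(\tau)\bigr)$, such that for all $v\in V$ and $v'\in V'$
\begin{equation}\label{fe}
\Psi^*(s,v,v')=\Gamma(s,\pi\times\tau)\,\Psi(s,v,v').
\end{equation}
It is invertible for all but finitely many values of $q^{-s}$. If $A:\Wh(\pi_1)\to\Wh(\pi_2)$ is induced by a morphism $\pi_1\to\pi_2$, then \eqref{intertwine} holds.
\end{thm}
\begin{proof}
By \eqref{equiv} and Lemma \ref{rational}, away from the poles the coordinates of $\Psi$ and of $\Psi^*$ belong to
$$\Hom_{G_t}\bigl(V_{N_t,\psi}\otimes V',\nu^{\frac{r-t}2-s}\bigr).$$
By Lemma \ref{values}, each of the two families of coordinates is linearly independent. By Lemma \ref{dimension}, each is a basis of this space for all but finitely many values of $q^{-s}$. Hence they are related by a unique invertible matrix. With $v_1$ and $v'$ as in Lemma \ref{values} we have $\Gamma(s,\pi\times\tau)(e\otimes e')=\Psi^*(s,v_1,v')$. This proves the rationality. It also proves the last assertion, since both zeta integrals are compatible with morphisms.
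\end{proof}
\begin{remark}
A different lift of $w_t$ multiplies $\Gamma(s,\pi\times\tau)$ by a root of unity independent of $\pi$ and $\tau$. If $n=1$ and $D=F$, a change of variables turns \eqref{fe} into the functional equation of Theorem 2.7 in \cite{JPSS}. In that case $\Gamma(s,\pi\times\tau)=\omega_\tau(-1)^{r-1}\gamma(s,\pi\times\tau,\psi)$, where $\omega_\tau$ is the central character of $\tau$.
\end{remark}

\subsection{Stable subspaces}
\begin{deff}
A subspace $S\subset\Wh(\pi)$ is called $t$-stable if, for every irreducible anti-genuine representation $\tau$ of $\bG_t$ and every $s$ which is not a pole, $\Gamma(s,\pi\times\tau)$ maps $S\otimes\Wh(\tau)$ into itself.
\end{deff}
\begin{lem}\label{iff}
If $S$ is $t$-stable and $v\in V$, then
$$W_v(\bG_t)\subset S\iff W_v^*(\bG_t)\subset S.$$
\end{lem}
\begin{proof}
We claim that $W_v(\bG_t)\subset S$ if and only if $\Psi(s,v,v')$ takes its values in $S\otimes\Wh(\tau)$ for all $\tau$ and $v'$. One direction is clear. For the other, let $\xi$ be a linear functional on $\Wh(\pi)$ which vanishes on $S$. Let $f$ be the product of $\xi\circ W_v$ and the characteristic function of a fiber of $\nu$ in $\bG_t$. By Lemma \ref{rational}, $f\in\mathcal S$. Up to a positive constant, $\int fW_{v'}$ is a coefficient in the expansion of $(\xi\otimes1)\Psi(s,v,v')$ in powers of $q^{-s}$, so it is zero. Lemma \ref{complete} gives $f=0$, and the claim follows. The same argument applies to $W_v^*$ and $\Psi^*$.

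Since $S\otimes\Wh(\tau)$ is finite dimensional and is preserved by $\Gamma(s,\pi\times\tau)$, it is also preserved by the inverse matrix. The lemma now follows from \eqref{fe}.
\end{proof}

\section{The converse theorem}\label{conv}
\subsection{Two rules for zero sets}
\begin{prop}\label{rules}
Let $1\leq m\leq r-1$, let $S\subset\Wh(\pi)$ be $m$-stable and let $v\in V$.
\begin{enumerate}
\item If $P\subset\ZS(v)$, then $w_t\in\ZS(v)$ for all $0\leq t\leq m$.
\item If $P'\subset\ZS(v)$, then $\ZS(v)$ contains every $g\in G$ whose first column vanishes below row $m+1$.
\end{enumerate}
\end{prop}
\begin{proof}
We use the notation of Section \ref{roots} with $m$ in place of $t$. We first show that for every $v\in V$
\begin{align}
P\subset\ZS(v)&\ \Longrightarrow\ w_mP\subset\ZS(v),\label{first}\\
P'\subset\ZS(v)&\ \Longrightarrow\ w_m^{-1}P'\subset\ZS(v).\label{second}
\end{align}
By \eqref{translate} it suffices to show that $\ZS(v)$ contains $w_m$ in the first case and $w_m^{-1}$ in the second.

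Suppose that $P\subset\ZS(v)$. Since $G_mX\subset P$, the vector $v^\sharp$ of Lemma \ref{exchange} satisfies $W_{v^\sharp}(\bG_m)\subset S$. By Lemma \ref{iff}, $W_v(w_m)=W^*_{v^\sharp}(1)\in S$.

Suppose that $P'\subset\ZS(v)$, and put $v_1=\pi(w_m)^{-1}v$. The groups $Y$ and $G_m$ fix $e_{m+1}$, so $w_mYG_mw_m^{-1}\subset P'$. Hence $W^*_{v_1}(\bG_m)\subset S$. By Lemma \ref{iff}, $W_v(w_m^{-1})=W_{v_1}(1)\in S$.

Next, $Z$ normalizes $U$ and fixes $\psi$, so $\overline Z$ acts on $\Wh(\pi)$. We show that it preserves $S$. Let $e\in S$, and let $v_e$ be the vector given by Corollary \ref{lift}. By \eqref{second}, $\ZS(v_e)$ contains $Uw_m^{-1}P'$. This is the set of matrices whose first column has the entry $1$ in row $m+1$ and vanishes below it. For $\lambda\in D^*$ it contains
$$\lambda I_r\cdot\bigl(I_r+\lambda^{-1}E_{m+1,1}\bigr),$$
where $E_{m+1,1}$ is an elementary matrix. If $\lambda$ is large, a lift of the second factor fixes $v_e$, and so the lifts of $\lambda I_r$ map $e$ into $S$. Letting $e$ run over a basis of $S$, we see that the lifts of $\lambda I_r$ map $S$ onto itself for all large $\lambda$. These elements generate $\overline Z$.

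Consequently, every set $\ZS(v)$ is stable on the left under $UZ$. The set $UZw_mP$ consists of those $g$ for which the first non-zero entry in the last row of $g^{-1}$ is in column $r-m$. The last row of $w_t^{-1}$ has its non-zero entry in column $r-t$, so $w_t$ lies in the closure of $UZw_mP$ when $t\leq m$. Similarly, $UZw_m^{-1}P'$ consists of those $g$ for which the last non-zero entry in the first column is in row $m+1$. Its closure contains every $g$ whose first column vanishes below row $m+1$. Since $\ZS(v)$ is closed, both assertions follow from \eqref{first} and \eqref{second}.
\end{proof}

\subsection{Stable subspaces and subrepresentations}
In Sections 5.2 and 5.3, $m$ is a fixed integer with $\lfloor r/2\rfloor\leq m\leq r-1$.
\begin{thm}\label{main}
Let $\pi$ be a genuine representation of $\bG$ of finite length. A subspace $S\subset\Wh(\pi)$ is $m$-stable if and only if $S=\Wh(\pi_0)$ for a subrepresentation $\pi_0$ of $\pi$.
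\end{thm}
\begin{proof}
The spaces $\Wh(\pi_0)$ are $m$-stable by the last assertion of Theorem \ref{FE}. Conversely, let $S$ be $m$-stable. The vectors $v$ with $\ZS(v)=G$ form a subrepresentation $\pi_0$, and $\Wh(\pi_0)\subset S$. Given $e\in S$, we have to find $v$ with $W_v(1)=e$ and $\ZS(v)=G$.

Put $t=r-1-m$. The assumption on $m$ says that $0\leq t\leq m$. Let
$$\mathcal C=\{g\in G\mid g_{r,1}=\dots=g_{r,t+1}=0\}.$$
This is a closed union of Bruhat cells, and $P\mathcal C=\mathcal C$.

\emph{Step 1. There exists $v$ with $W_v(1)=e$ and $\mathcal C\subset\ZS(v)$.}
By Corollary \ref{lift} there is $v_e$ with $W_{v_e}(1)=e$ and $P'\subset\ZS(v_e)$. Let $BwB$ be a relevant cell in $\mathcal C$ and put $j_0=w^{-1}(r)$. Then $j_0\geq t+2$. The sequence $w(1),\dots,w(j_0)$ ends at $r$ and rises by at most $1$ at each step. It cannot fall, for after a fall from $w(j)$ it would have to take the value $w(j)$ a second time in order to reach $r$. Hence
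$$w(1)=r-j_0+1\leq m.$$
So the first column of every element of $BwB$ vanishes below row $m$. By the second part of Proposition \ref{rules}, $BwB\subset\ZS(v_e)$. Lemma \ref{cells} now gives the required $v$, which we fix.

\emph{Step 2. We have $P'w_tU\subset\ZS(v)$.}
If $g\in\mathcal C$, then $Pg\subset\ZS(v)$. By \eqref{translate} and the first part of Proposition \ref{rules}, which applies because $t\leq m$, we get $w_tg\in\ZS(v)$. Thus $\ZS(v)$ contains the closure of $Uw_t\mathcal C$. This closure is stable on the right under $U$, so it is enough to show that it contains $P'w_t$.

The set $w_t\mathcal C$ consists of the matrices in which row $m+1$ begins with $t+1$ zeros. The set $P'w_t$ consists of the matrices whose column $t+1$ is $e_1$. Let $g\in P'w_t$. After an arbitrarily small change in its lower left $t\times t$ block, we may assume that this block is invertible. The block occupies rows $m+2,\dots,r$. Subtracting from row $m+1$ a left linear combination of these rows, we can make the first $t$ entries of row $m+1$ zero. Its entry in column $t+1$ remains zero, since this column is $e_1$ and $m\geq1$. Hence $g\in Uw_t\mathcal C$.

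\emph{Step 3. We have $\ZS(v)=G$.}
Let $u\in U$. By Step 2, \eqref{translate} and the second part of Proposition \ref{rules}, $\ZS(v)$ contains $hw_tu$ whenever the first column of $h$ vanishes below row $m+1$. In other words, $gu\in\ZS(v)$ whenever column $t+1$ of $g$ vanishes below row $m+1$. This holds for every antidiagonal $g$, because $r-t=m+1$. Since $\ZS(v)$ is stable on the left under $U$, it contains the open Bruhat cell. Being closed, it equals $G$.
\end{proof}

\subsection{Irreducible representations}
\begin{thm}\label{converse}
Let $\pi_1$ and $\pi_2$ be irreducible genuine representations of $\bG$, and let $A:\Wh(\pi_1)\to\Wh(\pi_2)$ be a non-zero linear map. Suppose that
$$(A\otimes 1)\,\Gamma(s,\pi_1\times\tau)=\Gamma(s,\pi_2\times\tau)\,(A\otimes 1)$$
for every irreducible anti-genuine representation $\tau$ of $\bG_m$. Then $A$ is induced by an isomorphism $\pi_1\cong\pi_2$.
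\end{thm}
\begin{proof}
By Theorem \ref{FE}, the $\gamma$-matrix of $\pi_1\oplus\pi_2$ is the direct sum of the two $\gamma$-matrices. Hence the graph of $A$ is $m$-stable. By Theorem \ref{main} it equals $\Wh(\pi_0)$ for some $\pi_0\subset\pi_1\oplus\pi_2$. Since $A\neq0$, the subrepresentation $\pi_0$ is none of $0$, $\pi_1$, $\pi_2$ and $\pi_1\oplus\pi_2$. It is therefore the graph of an isomorphism, and this isomorphism induces $A$.
\end{proof}
Note that we made no assumption on the action of the scalar matrices.

Let $\tau$ be an irreducible anti-genuine representation of $\bG_m$, let $\beta$ be a linear functional on $\End\bigl(\Wh(\tau)\bigr)$ and let $k\in\Z$. For $\alpha=(\tau,\beta,k)$ define
$$\Gamma_\pi(\alpha)\in\End\bigl(\Wh(\pi)\bigr)$$
to be the coefficient of $q^{-ks}$ in the Laurent expansion of $(1\otimes\beta)\bigl(\Gamma(s,\pi\times\tau)\bigr)$ at $q^{-s}=0$. A subspace of $\Wh(\pi)$ is $m$-stable if and only if it is preserved by all these operators.
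\begin{cor}\label{traces}
Let $\pi$ be a generic irreducible genuine representation of $\bG$.
\begin{enumerate}
\item The operators $\Gamma_\pi(\alpha)$ generate the algebra $\End\bigl(\Wh(\pi)\bigr)$. In particular, they commute if and only if $\pi$ has a unique Whittaker model.
\item The isomorphism class of $\pi$ is determined by the numbers
$$\operatorname{tr}\bigl(\Gamma_\pi(\alpha_1)\cdots\Gamma_\pi(\alpha_l)\bigr),\qquad l\geq0.$$
\end{enumerate}
\end{cor}
\begin{proof}
Regard $\Wh(\pi)$ as a module over the free algebra on the symbols $\alpha$. It is simple by Theorem \ref{main}, and Burnside's theorem gives the first assertion. A finite dimensional simple module is determined by its character, so the second assertion follows from Theorem \ref{converse}.
\end{proof}

\subsection{A remark on conjugacy classes}
In Theorem \ref{converse} a single map $A$ serves for all the twists. This cannot be weakened to the requirement that the two $\gamma$-matrices be conjugate for each twist separately.

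Let $D=F$, let $n>r$ be a prime and assume that $F$ contains the $n^{th}$ roots of unity. Let $\bG$ be the $n$-fold Kazhdan--Patterson cover with twisting parameter $c$, where $r(2c+1)\equiv1\pmod n$.
\begin{prop}\label{example}
Let $\pi$ be a generic irreducible genuine representation of this group, and let $\chi$ be a character of $F^*$ of order $n$, viewed as a character of $\bG$ through the determinant. Then $\pi\otimes\chi\not\cong\pi$. However, for every $1\leq t\leq r-1$ and every irreducible anti-genuine representation $\tau$ of $\bG_t$, the matrices $\Gamma\bigl(s,(\pi\otimes\chi)\times\tau\bigr)$ and $\Gamma(s,\pi\times\tau)$ are conjugate by a matrix independent of $s$.
\end{prop}
\begin{proof}
For $1\leq k\leq r$, the commutator of lifts of $\lambda I_k$ and $g\in\GL_k(F)$ is
$$(\lambda,\det g)_n^{k(2c+1)-1},$$
where $(\cdot,\cdot)_n$ is the Hilbert symbol, see Lemma 4.1 of \cite{KLZ}. For $k=r$ the exponent is divisible by $n$, so $\overline Z$ is central. Since $\chi^r\neq1$, the central characters of $\pi$ and $\pi\otimes\chi$ differ.

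For $k=t<r$ the exponent is prime to $n$. The Hilbert symbol is non-degenerate, so conjugation by a suitable lift of a scalar matrix of $G_t$ carries $\tau$ to $\tau\otimes\chi$. Thus $\tau\cong\tau\otimes\chi$. Since $n$ is odd, $\chi(\det w_t)=1$, and the definition of the zeta integrals gives
$$\Gamma\bigl(s,(\pi\otimes\chi)\times\tau\bigr)=\Gamma\bigl(s,\pi\times(\tau\otimes\chi)\bigr).$$
The isomorphism $\tau\cong\tau\otimes\chi$ induces the required conjugation.
\end{proof}
In particular, the traces and determinants of the $\gamma$-matrices do not in general determine a generic representation of a covering group.

\begin{thebibliography}{99}
\bibitem{ALST} M. Adrian, B. Liu, S. Stevens and G. K.-F. Tam, On the sharpness of the bound for the local converse theorem of $p$-adic $\GL_{\rm prime}$, \emph{Proc. Amer. Math. Soc. Ser. B} 5 (2018).
\bibitem{BZ} I. N. Bernstein and A. V. Zelevinsky, Representations of the group $\GL(n,F)$ where $F$ is a non-archimedean local field, \emph{Russian Math. Surveys} 31 (1976).
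\bibitem{Chai} J. Chai, Bessel functions and local converse conjecture of Jacquet, \emph{J. Eur. Math. Soc.} 21 (2019).
\bibitem{Chen} J.-P. J. Chen, The $n\times(n-2)$ local converse theorem for $\GL(n)$ over a $p$-adic field, \emph{J. Number Theory} 120 (2006).
\bibitem{CPS} J. W. Cogdell and I. I. Piatetski-Shapiro, Converse theorems for $\GL_n$, II, \emph{J. Reine Angew. Math.} 507 (1999).
\bibitem{CST} J. W. Cogdell, F. Shahidi and T.-L. Tsai, Local Langlands correspondence for $\GL_n$ and the exterior and symmetric square $\varepsilon$-factors, \emph{Duke Math. J.} 166 (2017).
\bibitem{FP} D. Fratila and D. Prasad, Homological duality for covering groups of reductive $p$-adic groups, \emph{Pure Appl. Math. Q.} 18 (2022).
\bibitem{GSS} F. Gao, F. Shahidi and D. Szpruch, Local coefficients and gamma factors for principal series of covering groups, \emph{Mem. Amer. Math. Soc.} 283 (2023).
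\bibitem{Haan} J. Haan, The local converse theorem for ${\rm Mp}_{2n}$: the generic case, arXiv:2212.05234.
\bibitem{Hen} G. Henniart, Caract\'erisation de la correspondance de Langlands locale par les facteurs $\varepsilon$ de paires, \emph{Invent. Math.} 113 (1993).
\bibitem{JL} H. Jacquet and B. Liu, On the local converse theorem for $p$-adic $\GL_n$, \emph{Amer. J. Math.} 140 (2018).
\bibitem{JPSS81} H. Jacquet, I. I. Piatetski-Shapiro and J. Shalika, Conducteur des repr\'esentations du groupe lin\'eaire, \emph{Math. Ann.} 256 (1981).
\bibitem{JPSS} H. Jacquet, I. I. Piatetski-Shapiro and J. Shalika, Rankin--Selberg convolutions, \emph{Amer. J. Math.} 105 (1983).
\bibitem{JNS} D. Jiang, C. Nien and S. Stevens, Towards the Jacquet conjecture on the local converse problem for $p$-adic $\GL_n$, \emph{J. Eur. Math. Soc.} 17 (2015).
\bibitem{KLZ} E. Kaplan, E. Lapid and J. Zou, Classification of irreducible representations of metaplectic covers of the general linear group over a non-archimedean local field, \emph{Represent. Theory} 27 (2023), arXiv:2206.14731.
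\bibitem{KS} E. Kaplan and D. Szpruch, A note on the representation theory of central extensions of reductive $p$-adic groups, \emph{Comm. Algebra} 51 (2023).
\bibitem{KP} D. A. Kazhdan and S. J. Patterson, Metaplectic forms, \emph{Publ. Math. IH\'ES} 59 (1984).
\bibitem{MW} C. M\oe glin and J.-L. Waldspurger, \emph{Spectral decomposition and Eisenstein series}, Cambridge University Press, 1995.
\bibitem{Patel} S. P. Patel, A theorem of M\oe glin and Waldspurger for covering groups, \emph{Pacific J. Math.} 273 (2015).
\bibitem{Sz} D. Szpruch, On Shahidi local coefficients matrix, \emph{Manuscripta Math.} 159 (2019).
\bibitem{YZ} P. Yan and Q. Zhang, Product of Rankin--Selberg convolutions and a new proof of Jacquet's local converse conjecture, arXiv:2309.10445.
\end{thebibliography}
\end{document}
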